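\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
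\newcommand{\fs}{\mathfrak{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ent}{\mathsf{e}}
\newcommand{\ha}{\mathsf{a}}
\newcommand{\hb}{\mathsf{b}}
\newcommand{\hc}{\mathsf{c}}
\newcommand{\Nr}{\mathrm{N}}
\newcommand{\de}{\,\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\off}{off}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\st}{st}

\title{Mixing of torus packets of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Michel--Venkatesh mixing conjecture for totally real fields of any degree $n\geq 3$ without intermediate subfields, for any number of factors and with no splitting condition.
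By the joinings theorem of Einsiedler and Lindenstrauss, it suffices to keep the packets away from translated Hecke correspondences.
A finitary form of the high entropy method shows that mass close to such a correspondence is polynomially close to it.
We exclude this by counting lattice points and by a random walk on the Arakelov class group.
The steps of the walk are ideals of small norm, which exist by the recent zero-free half-plane for Dedekind zeta functions.
\end{abstract}
\maketitle

\section{Introduction}

Consider a totally real number field $K$ of degree $n$, with ring of integers $\Ocal$ and discriminant $D$.
We order the embeddings of $K$ and view $K$ inside the algebra $\R^n$, on which we set $\Nm(t)=t_1\cdots t_n$.
The (oriented) \emph{Arakelov class group} of $K$ is the set of lattices
\begin{align*}
\Ccal_K=\{t\fa:\ t\in\R^n,\ \fa\text{ a fractional ideal},\ |\Nm(t)|\,\Nr\fa=1\},
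\end{align*}
a compact abelian group under $(t\fa)(t'\fa')=tt'\fa\fa'$.
The rescaling $[\Lambda]=D^{-1/2n}\Lambda$ maps it to the space $X=\SL_n(\R)/\SL_n(\Z)$ of unimodular lattices.
The image is the \emph{packet} of $K$.
It is a finite union of compact orbits of the group $A<\SL_n(\R)$ of positive diagonal matrices.
For $\underline{\sigma}=(\sigma_1,\ldots,\sigma_k)\in\Ccal_K^k$, let $\mu_{K,\underline{\sigma}}$ be the image of the Haar probability measure on $\Ccal_K$ under
\begin{align*}
\Lambda\mapsto\big([\sigma_1\Lambda],\ldots,[\sigma_k\Lambda]\big)\in X^k.
\end{align*}

One would like to know when these $k$ lattices behave like independent samples of the Haar probability measure $m_X$.
An obstruction is measured by the minimum
\begin{align*}
\min(\sigma):=\min_{v\in\sigma\setminus\{0\}}\|v\|.
\end{align*}
Indeed, multiplication by a non-zero $v\in\sigma$ maps $[\Lambda]$ onto a sublattice of $[\sigma\Lambda]$.
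So if $\min(\sigma_i^{-1}\sigma_{i'})$ stays bounded for some $i\neq i'$, the measures $\mu_{K,\underline\sigma}$ live on a fixed closed null set.
The mixing conjecture of Michel and Venkatesh \cite{MV} predicts, for quadratic fields, that this is the only obstruction.
In higher degree a fixed subfield is a further obstruction, already for $k=1$.
Excluding subfields, one arrives at the following analogue of their conjecture.

\begin{conj}\label{conj}
Fix $n\geq2$ and $k\geq1$.
Let $K_j$ be totally real fields of degree $n$ without intermediate subfields and with discriminant tending to infinity.
If $\underline\sigma_j\in\Ccal_{K_j}^k$ satisfy
\begin{align}\label{eq:minima}
\min(\sigma_{j,i}^{-1}\sigma_{j,i'})\to\infty\quad\text{for all }i\neq i',
\end{align}
then $\mu_{K_j,\underline\sigma_j}\to m_X^{\otimes k}$ in the weak${}^\ast$-topology.
\end{conj}

For $n=2$, the case $k=1$ is Duke's theorem \cite{Duke}.
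Mixing has been studied mostly for imaginary quadratic fields.
Ellenberg, Michel and Venkatesh \cite{EMV} treated a restricted range of shifts.
Khayutin \cite{Kh} treated all shifts, assuming two fixed split primes and the absence of Landau--Siegel zeros.
Blomer, Brumley and Khayutin \cite{BBK} gave a proof under the generalized Riemann hypothesis.
We refer to \cite{BM,BBR,RC} for further recent work on forms of $\SL_2$.

For $n\geq3$, the available results concern $k=1$.
Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} settled $n=3$, and preprints of OpenAI \cite{OAIpackets} cover prime degrees as well as $n=4$ and $n=6$.
To our knowledge, Conjecture~\ref{conj} was open for every $n\geq 3$ and $k\geq2$, in particular for cubic fields.
We prove all of these cases.

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj} holds for all $n\geq3$ and all $k\geq1$.
\end{theorem}

For example, let $\fs$ be an ideal and $\sigma=(\Nr\fs)^{1/n}\fs^{-1}$.
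Then $\min(\sigma)^n$ is at least the smallest norm of an integral ideal in the class of $\fs$, which is the quantity appearing in \cite{MV}.
One may also take $\sigma=a\Ocal$ with $a\in A$ and obtain mixing of the diagonal flow along the packets.
The next theorem allows subfields of large discriminant and isolates what we need to know about ideals.

\begin{theorem}\label{thm:main2}
Fix $n\geq3$, $k\geq1$ and $\eta>0$.
Let $K_j$ be totally real fields of degree $n$ with discriminants $D_j\to\infty$ such that:
\begin{enumerate}[label=\textnormal{(H\arabic*)}]
\item\label{H1} Every subfield of $K_j$ other than $\Q$ has discriminant at least $D_j^\eta$.
\item\label{H2} For every fixed $\theta>0$, the field $K_j$ has at least $D_j^{\theta-o(1)}$ integral ideals of norm at most $D_j^\theta$.
\end{enumerate}
Then $\mu_{K_j,\underline\sigma_j}\to m_X^{\otimes k}$ if and only if \eqref{eq:minima} holds.
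\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:main2}]
Condition \ref{H1} holds with $\eta=1$.
Extending \cite{OAIqrh}, Cureton and Thorner \cite{CT} proved that the Dedekind zeta function of every number field has no zero with $\mathrm{Re}(s)>\frac{31}{32}$; Liu \cite[Thm.~17.1]{Liu} obtains a larger half-plane.
The explicit formula then gives
\begin{align*}
\sum_{\Nr\mathfrak p^l\leq Y}\ln\Nr\mathfrak p=Y+O_n\big(Y^{31/32}\ln^2(DY)\big),
\end{align*}
and \ref{H2} follows.
\end{proof}

\begin{remark}
The works \cite{CT,Liu} are recent preprints, and they enter only in the deduction above.
The proof of Theorem~\ref{thm:main2} relies on published results alone.
It includes the case $k=1$, which we need in all degrees, and it gives no rate of convergence.
\end{remark}

Like Khayutin \cite{Kh}, we apply the classification of joinings \cite{EL} and then have to exclude measures on translated Hecke correspondences.
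He does so with a sharp sieve bound.
Our bounds lose a factor $D^{o(1)}$ and are useful only at polynomial scales.
Kim, Wieser and Yang \cite{KWY} showed, for rank one tori, that a small power saving in a correlation bound at such scales can be played against intermediate measures to produce a Haar component.
To remove the intermediate measures entirely, we connect bounded and polynomial scales by a finitary version of the commutator argument of Einsiedler and Katok \cite{EK}.
The unfolding over lattice vectors is as in \cite{ELMV}.
The use of unipotent displacements near a singular set goes back to Dani and Margulis \cite{DM}, and multiscale entropy arguments of the kind we use are common in fractal geometry (see e.g.~\cite{Hochman}).

\subsection{Structure of the article}
\begin{itemize}
\item In \S\ref{sec:counting}, we bound the measure of several subsets of the packet by counting lattice points.
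\item In \S\ref{sec:rigidity}, we deduce Theorem~\ref{thm:main2} from measure rigidity and two statements: a separation estimate (Proposition~\ref{prop:separation}) and a recurrence theorem for root groups (Theorem~\ref{thm:recurrence}).
\item In \S\ref{sec:separation}, we prove the separation estimate. This is the only place where \ref{H2} is used.
\item In \S\ref{sec:entropy}, we attach an entropy function to each root and show that a root is recurrent wherever its entropy is positive.
\item In \S\ref{sec:commutator}, we prove the required positivity.
\end{itemize}
Appendix~\ref{sec:appendix} contains a routine lemma comparing boxes with partitions.

\subsection{Some notations}
We usually omit the index $j$.
Implicit constants may depend on $n$ and $\eta$, and $\log$ is taken to base $2$.
We write $\|\cdot\|$ for the largest absolute value of an entry of a vector or matrix, and $\one_I$ for the indicator vector of $I\subset\{1,\ldots,n\}$.
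For a matrix $g$, let $\diag(g)\in\R^n$ be its diagonal and $\off(g)=\max_{p\neq q}|g_{pq}|$.
Vectors are identified with diagonal matrices.

A \emph{root} is a pair $\alpha=(p,q)$ with $p\neq q$, also written $pq$.
We set $\alpha(t)=t_p-t_q$ and $u_\alpha(s)=1+sE_{pq}$.
A \emph{cut} is a set of roots $I\times I^c$ with $\emptyset\neq I\subsetneq\{1,\ldots,n\}$.
For $t\in\R^n$, let $a_t\in A$ be the multiple of $(2^{t_1},\ldots,2^{t_n})$ of determinant one.

A lattice $x$ has dual $x^\vee$ and successive minima $\lambda_1(x)\leq\ldots\leq\lambda_n(x)$.
Let $\Hom(x,y)$ be the set of real matrices $g$ with $gx\subset y$, and $\End(x)=\Hom(x,x)$.
By Minkowski's theorems, any $x\in X$ satisfies $\lambda_1(x)\leq1$ and
\begin{align}\label{eq:endlower}
\|\gamma\|\gg\lambda_1(x)/\lambda_n(x)\gg\lambda_1(x)^n\quad\text{for }0\neq\gamma\in\End(x).
\end{align}

\section{Translation into lattice point counts}\label{sec:counting}

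From now on the fields satisfy \ref{H1}, and we set $\kappa=\eta/n^2$.
We write $|E|$ for the Haar probability of $E\subset\Ccal=\Ccal_K$.

A non-zero $v\in[\Lambda]$ gives an integral ideal $\fb=D^{1/2n}v\Lambda^{-1}$ of norm $\sqrt D\,|\Nm(v)|$, and $(\fb,v)$ determines $\Lambda$.
Hence for $F\geq0$
\begin{align}\label{eq:unfold}
\int_{\Ccal}\sum_{v\in[\Lambda]\setminus\{0\}}F(\Lambda,v)\de\Lambda
=\frac1V\sum_{\fb\subset\Ocal}\ \int_{|\Nm(v)|=\Nr\fb/\sqrt D}F(D^{1/2n}v\fb^{-1},v)\de^\times v.
\end{align}
Here $\mathrm{d}^\times v$ is induced by a fixed Haar measure on $\{|\Nm|=1\}$, and $V$ is the corresponding volume of $\Ccal$.
It is comparable to the class number times the regulator, so $V=D^{1/2+o(1)}$ by the Brauer--Siegel theorem.
For each $\fb$, the region $\|v\|\leq2$ in \eqref{eq:unfold} has measure $\ll(\log D)^{n-1}$.
We use freely that an integral ideal of norm $D^{O(1)}$ has $D^{o(1)}$ divisors and shares its norm with at most $D^{o(1)}$ ideals.

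\begin{lemma}\label{lem:cusp}
For $0<\delta\leq1$ we have $|\{\Lambda:\lambda_1([\Lambda])\leq\delta\}|\leq D^{o(1)}\delta^n$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:unfold} to the indicator of $\|v\|\leq\delta$.
Only ideals with $\Nr\fb\leq\delta^n\sqrt D$ contribute.
\end{proof}

For $\sigma\in\Ccal$, $c\in\R^n$, $s\in\R$ and $\delta>0$, let $S_\sigma(c,s,\delta)$ be the set of $\Lambda\in\Ccal$ for which there are non-zero $v\in[\Lambda]$ and $w\in[\sigma\Lambda]^\vee$ with $\|v\|,\|w\|\leq2$ and
\begin{align*}
\langle c,vw\rangle\in s+\Z+[-\delta,\delta].
\end{align*}

\begin{lemma}\label{lem:slab}
The following bounds hold uniformly in $s$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\|c\|\asymp1$ and $\delta\geq\min(\sigma)^{-1}$, then $|S_\sigma(c,s,\delta)|\leq D^{o(1)}\delta$.
\item If $c$ has distance at least $\rho\in(0,1]$ from $\R(1,\ldots,1)$ and $\delta\geq D^{-\kappa}$, then $|S_\Ocal(c,s,\delta)|\leq D^{o(1)}(1+\|c\|)\delta/\rho$.
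\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fd$ be the different.
The product $u=vw$ lies in $\sigma^\vee=\sigma^{-1}\fd^{-1}$, a lattice of covolume $D^{-1/2}$ which does not depend on $\Lambda$.
The ideal $\fb$ attached to $v$ divides the integral ideal $u\sigma\fd$, whose norm is $\ll D$.
So \eqref{eq:unfold} gives
\begin{align*}
|S_\sigma(c,s,\delta)|\leq D^{-1/2+o(1)}\,\#\big\{u\in\sigma^\vee:\|u\|\leq4,\ \langle c,u\rangle\in s+\Z+[-\delta,\delta]\big\}.
\end{align*}

In (i), the points $u$ lie in $O(1)$ slabs of width $O(\delta)$.
By transference, $\sigma^\vee$ has a fundamental domain of diameter $\ll\min(\sigma)^{-1}\leq\delta$.
Comparing volumes, there are $\ll\delta\sqrt D$ points.

In (ii), the trace of $u$ is a bounded integer, so $u$ lies in one of $O(1)$ cosets of $\fd^{-1}\cap H$, where $H=\{\Tr=0\}$.
This lattice has covolume $\asymp D^{-1/2}$ in $H$, and its dual is the orthogonal projection of $\Ocal$ to $H$.
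For $\xi\in\Ocal\setminus\Z$, condition \ref{H1} gives
\begin{align*}
D^\eta\leq\mathrm{disc}(\Q(\xi))\leq\max_{p,q}|\xi_p-\xi_q|^{n^2}.
\end{align*}
Thus the dual has minimum $\gg D^\kappa$, and $\fd^{-1}\cap H$ has a fundamental domain of diameter $\ll D^{-\kappa}$.
In each coset, the points $u$ lie in $O(1+\|c\|)$ slabs of width $O(\delta/\rho)$, and we compare volumes again.
\end{proof}

\begin{lemma}\label{lem:endo}
Let $M\geq1$ and $D^{-\kappa}\leq\delta\leq1$.
The set of $\Lambda$ for which $\End([\Lambda])$ contains a non-scalar $\gamma$ with $\|\gamma\|\leq M$ and $\off(\gamma)\leq\delta$ has measure at most $D^{o(1)}M^{n^2+1}\delta^{1/2}$.
\end{lemma}

\begin{proof}
The characteristic polynomial of $\gamma$ is integral, so it has $O(M^{n^2})$ possible values.
By Gershgorin's theorem, each diagonal entry of $\gamma$ is within $O(\delta)$ of an eigenvalue.
Hence $\diag(\gamma)=c+O(\delta)$ for one of $O(M^{n^2})$ fixed real vectors $c$ of norm $O(M)$.

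Suppose that $c$ is within $\delta^{1/2}$ of $\R(1,\ldots,1)$.
Then $n\gamma-\Tr(\gamma)$ is a non-zero endomorphism of norm $\ll\delta^{1/2}$, and we conclude by \eqref{eq:endlower} and Lemma~\ref{lem:cusp}.
Otherwise, take shortest vectors $v\in[\Lambda]$ and $w\in[\Lambda]^\vee$.
As $\langle\gamma v,w\rangle\in\Z$, we have $\Lambda\in S_\Ocal(c,0,O(\delta))$, and Lemma~\ref{lem:slab}(ii) applies with $\rho=\delta^{1/2}$.
\end{proof}

\section{Measure rigidity and reduction to root recurrence}\label{sec:rigidity}

The necessity of \eqref{eq:minima} was explained in the introduction.
For sufficiency, the main cases are $k=1,2$.
We fix classes $\sigma=\sigma_j$ with $\min(\sigma)\to\infty$ and write $\mu^{(1)}=\mu_{K,(\Ocal)}$ and $\mu^{(2)}=\mu_{K,(\Ocal,\sigma)}$.
Both marginals of $\mu^{(2)}$ equal $\mu^{(1)}$.

\subsection{Ultraproducts}
It suffices to prove convergence along an arbitrary non-principal ultrafilter, which we fix.
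Sequences of real numbers, of Borel sets and of Borel functions define hyperreal numbers, internal sets and internal functions.
The symbols $O(\cdot)$, $o(\cdot)$ and $\asymp$ refer to the ultrafilter, and $\st$ is the standard part.
Parameters that do not depend on $j$ are called \emph{fixed}.

For $k=1,2$, let $(\Omega_k,\PP)$ be the ultraproduct of the spaces $(X^k,\mu_j^{(k)})$ with its Loeb measure \cite{Loeb}.
Any measurable set agrees with an internal set up to a null set, and can be approximated from inside by internal sets.
If almost every point has a standard part, then $\st_*\PP$ is the limit of the measures $\mu^{(k)}_j$.

For an infinite hyperreal $T>0$, let $\Acal$ be the group of hyperreal vectors $t$ with $\|t\|=O(T)$.
It acts on $\Omega_k$ through $t\mapsto a_t$ and preserves $\PP$.
We call a set \emph{$\Acal$-invariant} if each $a_t$ preserves it up to a null set.

\begin{definition}
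A root $\alpha$ is \emph{recurrent} on a measurable set $E\subset\Omega_k$ if every subset of $E$ of positive measure contains two points $z$ and $hz$, where $h=(h_i)_{i\leq k}$ satisfies
\begin{align*}
h_i=u_\alpha(s_i)+O(2^{-T})\quad\text{and}\quad\max_i|s_i|\asymp1.
\end{align*}
\end{definition}

The following two statements are proved in \S\ref{sec:separation} and in \S\S\ref{sec:entropy}--\ref{sec:commutator}, respectively.

\begin{proposition}[Separation]\label{prop:separation}
Assume \ref{H2}, and fix $\theta>0$ and $R\geq1$.
The set of $(x,y)$ for which some invertible $g\in\Hom(x,y)$ satisfies $\|g\|,\|g^{-1}\|\leq R$ and $\off(g)\leq D^{-\theta}$ has $\mu^{(2)}$-measure tending to zero.
\end{proposition}

\begin{theorem}[Root recurrence]\label{thm:recurrence}
Given $T_0=o(\log D)$, there is an infinite hyperinteger $T$ with $T_0=o(T)$ and the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
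\item Every root is recurrent on $\Omega_1$.
\item Up to a null set, $\Omega_2$ is a union of $\Acal$-invariant sets $E_I$, one for each cut, such that every root in $I\times I^c$ is recurrent on $E_I$.
\end{enumerate}
\end{theorem}

We use the following observation twice.
Let $A$ act diagonally on a real vector space, with pairwise distinct weights.
Under iteration of a generic element of $A$, every line converges to a weight line.
By Poincar\'e recurrence,
\begin{equation}\label{eq:poincare}
\text{a finite $A$-invariant measure on the lines is carried by the weight lines.}
\end{equation}

\subsection{One factor}

\begin{proposition}\label{prop:onefactor}
We have $\mu^{(1)}\to m_X$.
\end{proposition}

\begin{proof}[Proof assuming Theorem~\ref{thm:recurrence}]
We first exclude escape of mass.
For $r<n$, let $E\subset\Omega_1$ be the set where $\lambda_{r+1}/\lambda_r$ is infinite.
For $x\in E$, let $W(x)$ be the span of the vectors of $x$ of norm at most $\lambda_r(x)$.
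A finite matrix $h$ of determinant one changes the minima by bounded factors.
So it preserves $E$, and $W(hx)=hW(x)$.
By \eqref{eq:poincare} for $\bigwedge^r\R^n$, the space $\st W(x)$ is almost surely a coordinate subspace $\R^I$.
If $\PP(E)>0$, one $I$ occurs on a set of positive measure.
For $p\notin I$ and $q\in I$, no $u_{pq}(s)$ with $s\neq0$ preserves $\R^I$.
This contradicts the recurrence of $(p,q)$.
By Mahler's criterion, almost every point therefore has a standard part, and $\nu=\st_*\PP$ is an $A$-invariant probability measure.

Let $\nu_x^\alpha$ be the leafwise measures of $\nu$ along $u_\alpha(\R)$.
There is a conull set on which $\nu_x^\alpha$ is proportional to the translate of $\nu_{ux}^\alpha$ by $u$ whenever $x$ and $ux$ both lie in it \cite[\S2.1]{EKL}.
If both measures are supported at the identity, then $u=1$.
Since $\alpha$ is recurrent, $\nu_x^\alpha$ is thus non-trivial almost everywhere.
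The same is true for almost every ergodic component, since passing to these components does not change the leafwise measures \cite[\S7]{ELpisa}.
Einsiedler and Katok \cite{EK} proved that, for $n\geq3$, an $A$-invariant ergodic probability measure on $X$ with non-trivial leafwise measures for all roots equals $m_X$.
Hence $\nu=m_X$.
\end{proof}

\subsection{Joinings}
Fix a lattice $A_0\simeq\Z^{n-1}$ in $A$.

\begin{theorem}[Special case of {\cite[Thm.~1.4, Cor.~1.5]{EL}}]\label{thm:EL}
Let $n\geq3$, and let $\nu$ be an $A_0$-invariant ergodic probability measure on $X^k$ whose $k$ marginals equal $m_X$.
Then $\nu$ is the uniform measure on an orbit $gH\SL_n(\Z)^k$, where $H$ has finite index in the real points of a $\Q$-subgroup of $\SL_n^k$.
If all projections of $\nu$ to pairs of factors equal $m_X^{\otimes2}$, then $\nu=m_X^{\otimes k}$.
\end{theorem}

\begin{lemma}\label{lem:Z}
Let $\nu\neq m_X^{\otimes2}$ be an $A$-invariant probability measure on $X^2$ with both marginals equal to $m_X$.
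Then the set of $(x,y)$ for which $\Hom(x,y)$ contains an invertible diagonal matrix has positive $\nu$-measure.
\end{lemma}

\begin{proof}
As $m_X$ is $A_0$-ergodic, almost every $A_0$-ergodic component of $\nu$ has marginals $m_X$.
It suffices to treat a component other than $m_X^{\otimes2}$.
By Theorem~\ref{thm:EL} it is carried by finitely many orbits $gH^\circ\SL_n(\Z)^2$, where $g=(g_1,g_2)$ and $A_0$ normalizes $gH^\circ g^{-1}$.
By Goursat's lemma, the Lie algebra of $H$ is the graph of a $\Q$-automorphism $\psi$ of $\mathfrak{sl}_n$.

The automorphism $\Ad(g_2)\psi\Ad(g_1)^{-1}$ commutes with $\Ad(A_0)$.
So it preserves each root space and equals $\Ad(c)$ for a real diagonal matrix $c$.
As $\psi=\Ad(g_2^{-1}cg_1)$ is rational, we may rescale $c$ so that $\gamma=g_2^{-1}cg_1$ is integral.
The orbit consists of pairs $(x,y)=(g_1h\Z^n,g_2\gamma h\gamma^{-1}\Z^n)$, and $cx=g_2\gamma h\Z^n\subset y$.
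\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2} assuming Proposition~\ref{prop:separation} and Theorem~\ref{thm:recurrence}]
By Proposition~\ref{prop:onefactor}, the limit is a probability measure with marginals $m_X$.
Since $m_X^{\otimes2}$ is $A_0$-ergodic, the last assertion of Theorem~\ref{thm:EL}, applied to ergodic components, reduces us to $k=2$.
After a translation in $\Ccal$, we have to show that $\mu^{(2)}\to m_X^{\otimes2}$.
Suppose that this fails.

\medskip
\textsc{Step 1:} \textit{The distance function.}

Let $\Dcal\subset(\R^\times)^n$ be a fixed closed ball on which $\Nm$ varies by less than $1$.
For $z=(x,y)$ set
\begin{align*}
\varphi(z)=\sup\{-\log\off(g):\ g\in\Hom(x,y),\ \diag(g)\in\Dcal\},
\end{align*}
and let $Z\subset\Omega_2$ be the set where $\varphi$ exceeds every fixed number.
This set is $A$-invariant.
It contains all $z$ for which $\Hom(\st x,\st y)$ meets the interior of $\Dcal$.
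So by Lemma~\ref{lem:Z} we can choose $\Dcal$ with $\PP(Z)>0$.

By Proposition~\ref{prop:separation} and a diagonal argument, there is $T_0=o(\log D)$ with $\varphi\leq T_0$ almost everywhere.
Take $T$ and the sets $E_I$ from Theorem~\ref{thm:recurrence}, and choose $I$ with $\PP(Z\cap E_I)>0$.

\medskip
\textsc{Step 2:} \textit{Uniqueness of the nearly diagonal map.}

The eigenvectors of a non-scalar rational matrix form a null set.
Hence for $m_X$-almost every lattice $x_0$, no non-scalar element of $\End(x_0)\otimes\Q$ has a coordinate vector as an eigenvector.
We discard the null set of $z=(x,y)$ which have no standard part or for which $\st x$ lacks this property.

\begin{claim*}
Let $g,g'\in\Hom(x,y)$ be finite.
Suppose that $\st g\in\Dcal$, that $\diag(\st g')\in\Dcal$, and that $\st g'$ has at most one non-zero entry off the diagonal.
Then $g=g'$.
\end{claim*}

Indeed, $\st(g^{-1}g')\in\End(\st x)\otimes\Q$ has a coordinate eigenvector, so it is a scalar.
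The scalar is positive because $\Dcal$ is connected.
The determinants of $g$ and $g'$ are integers that differ by less than $1$, so the scalar is $1$.
Then $g-g'$ is an infinitesimal element of $\Hom(x,y)$ and vanishes.

Thus for $z\in Z$ there is a unique $g(z)\in\Hom(x,y)$ with diagonal in $\Dcal$ and infinitesimal entries off the diagonal.
It satisfies $\off(g(z))=2^{-\varphi(z)}\geq2^{-T_0}$, and $g(az)=ag(z)a^{-1}$ for $a\in A$.
Apply \eqref{eq:poincare} to the standard part of the line spanned by $(g_{pq})_{p\neq q}$.
We find that almost every $z\in Z$ has a \emph{dominant root} $(p,q)$: every other off-diagonal entry of $g(z)$ is $o(|g_{pq}|)$.

\medskip
\textsc{Step 3:} \textit{Almost everywhere on $Z\cap E_I$, the dominant root lies in $I\times I^c$.}

Suppose that $(p,q)\notin I\times I^c$ is dominant on a subset of positive measure.
Since $n\geq3$, there is $r\notin\{p,q\}$ such that $I\times I^c$ contains $\alpha=(q,r)$ or $\alpha=(r,p)$.
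Recurrence of $\alpha$ gives two points $z$ and $hz$ in this subset.
Write $g=g(z)$.
By the claim, applied at $hz$,
\begin{align*}
g':=g(hz)=h_2gh_1^{-1}=u_\alpha(s_2)\,g\,u_\alpha(-s_1)+O(2^{-T}).
\end{align*}
As $\st g$ and $\st g'$ are both diagonal, we have $|s_1|\asymp|s_2|\asymp1$.
Moreover, $2^{-T}=o(|g_{pq}|)$, so $g'_{pq}=(1+o(1))g_{pq}$.
In the two cases we obtain, respectively,
\begin{align*}
g'_{pr}=(-s_1+o(1))g_{pq}\quad\text{and}\quad g'_{rq}=(s_2+o(1))g_{pq}.
\end{align*}
So $(p,q)$ is not dominant at $hz$, a contradiction.

\medskip
\textsc{Step 4:} \textit{Conclusion.}

Let $a=a_{-\one_I}$.
Conjugation by $a$ halves the entries in $I\times I^c$, so $\varphi\circ a=\varphi+1$ almost everywhere on $Z\cap E_I$.
For fixed $C$, put $F=\min\{T,(\varphi-C)_+\}$.
The function $F\circ a-F$ is bounded by $1$ in absolute value.
It equals $1$ almost everywhere on $Z\cap E_I$, and it vanishes where $\varphi\leq C-1$.
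Since $\PP(\{\varphi>C-1\}\setminus Z)\to0$ as $C\to\infty$, for large $C$ we have
\begin{align*}
\int_{E_I}\st(F\circ a-F)\de\PP>0.
\end{align*}

Replace $E_I$ by an internal set $E$.
By $\Acal$-invariance, $\max_{0\leq l\leq T}\mu^{(2)}(E\triangle a^lE)$ is infinitesimal.
Averaging over $0\leq l<T$, the integral above is the standard part of
\begin{align*}
\frac1T\int_E(F\circ a^T-F)\de\mu^{(2)}.
\end{align*}
But $F/T$ is bounded and almost everywhere infinitesimal, so this standard part is zero.
This contradiction proves the theorem.
\end{proof}

\section{Proving the separation estimate}\label{sec:separation}

Lemma~\ref{lem:slab}(i) controls the maps $g$ whose diagonal is known in advance.
The difficulty is that $\diag(g)$ may vary with $\Lambda$ in an $(n-1)$-dimensional family.
We show that it is unchanged under multiplication by small ideals, and that such ideals connect a large part of $\Ccal$.

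\begin{proof}[Proof of Proposition~\ref{prop:separation}]
We may assume $\theta\leq\kappa$, and we allow implicit constants to depend on $\theta$ and $R$.
Suppose that the proposition fails.
After passing to a subsequence, there are a fixed integer $N$, sets $B\subset\Ccal$ with $|B|\gg1$, and a measurable choice of maps $g_\Lambda\in\Hom([\Lambda],[\sigma\Lambda])$ for $\Lambda\in B$, as in the proposition, with $|\det g_\Lambda|=N$ and $(g_\Lambda)_{11}>0$.

Set $Q=D^{\theta/(20n^2)}$.
Remove from $B$ the set in Lemma~\ref{lem:endo} for $M=Q^3$ and $\delta=Q^3D^{-\theta}$, which has measure $o(1)$.
If $\Lambda\in B$ and $g'\in\Hom([\Lambda],[\sigma\Lambda])$, then $Ng_\Lambda^{-1}g'\in\End([\Lambda])$.
Since $\off(g_\Lambda^{-1})\ll D^{-\theta}$, we get
\begin{align}\label{eq:rigid}
\|g'\|\ll Q^2\ \text{ and }\ \off(g')\ll Q^2D^{-\theta}\quad\Longrightarrow\quad g'\in\R g_\Lambda.
\end{align}

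It follows that $\min(\sigma)\geq Q$ for large $j$.
Otherwise \eqref{eq:rigid} applies to a shortest vector of $\sigma$, so $g_\Lambda$ is diagonal.
Then $g_\Lambda\Lambda\subset\sigma\Lambda$ gives $g_\Lambda\in\sigma$, and so $\min(\sigma)\leq R$.

Partition $\R^n$ into cubes of side $1/Q$, and partition $B$ into sets $B_i$ according to the cube containing $\diag(g_\Lambda)$.
We have $\langle g_\Lambda v,w\rangle\in\Z$ for shortest vectors $v\in[\Lambda]$ and $w\in[\sigma\Lambda]^\vee$.
So $B_i\subset S_\sigma(c_i,0,O(1/Q))$, where $c_i$ is the center of the cube.
By Lemma~\ref{lem:slab}(i),
\begin{align}\label{eq:cells}
|B_i|\leq D^{o(1)}/Q.
\end{align}

Let $\rho$ be the law of $a(\Nr\fq)^{-1/n}\fq\in\Ccal$.
Here $a$ is uniform in a fixed ball in $A$, and $\fq$ is independent of $a$ and uniform among the integral ideals of norm at most $Q$.
Let $\mathcal P$ be the operator on $L^2(\Ccal)$ given by convolution with $\rho$ and with its reflection.
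It is positive semidefinite and fixes the constants.

Suppose that $\Lambda,\Lambda'\in B$ differ by a step of $\mathcal P$.
Then $\Lambda'$ is a scalar multiple of $a\fq\fq'^{-1}\Lambda$, with $a$ bounded and $\Nr\fq,\Nr\fq'\leq Q$.
Since $\Nr\fq\in\fq$ and $\Nr\fq'\in\fq'$, the matrix $\Nr\fq\,\Nr\fq'\,a^{-1}g_{\Lambda'}a$ lies in $\Hom([\Lambda],[\sigma\Lambda])$.
By \eqref{eq:rigid} and our normalization of determinant and sign, $a^{-1}g_{\Lambda'}a=g_\Lambda$.
So $\Lambda$ and $\Lambda'$ lie in the same $B_i$.
Hence
\begin{align*}
\sum_i\langle\mathcal P1_{B_i},1_{B_i}\rangle=\langle\mathcal P1_B,1_B\rangle\geq|B|^2.
\end{align*}
The spectral measures of the functions $1_{B_i}$ have total mass $|B|$.
By Jensen's inequality, for every fixed integer $r\geq1$
\begin{align}\label{eq:jensen}
\sum_i\langle\mathcal P^r1_{B_i},1_{B_i}\rangle\geq|B|^{r+1}\gg1.
\end{align}

Fix $r$ with $Q^{r/n}\geq\sqrt D$.
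By \ref{H2}, the density of $\rho^{*r}$ at $\Lambda$ is at most $D^{o(1)}VQ^{-r}$ times the number of solutions of
\begin{align*}
a(\Nr\fm)^{-1/n}\fm=\Lambda,\qquad\fm=\fq_1\cdots\fq_r,
\end{align*}
with $a\in A$ bounded and all $\Nr\fq_l\leq Q$.
For a solution, $v=(\Nr\fm)^{1/n}a^{-1}$ satisfies $v\Lambda=\fm$.
So $v\in\Lambda^{-1}$ and $\|v\|\ll Q^{r/n}$, and $v$ determines the solution up to $D^{o(1)}$ choices.
The lattice $\Lambda^{-1}$ has covolume $\sqrt D$ and $\lambda_1\geq1$, hence $\lambda_n\ll\sqrt D$.
There are thus $\ll Q^r/\sqrt D$ such vectors, and $\rho^{*r}$ has density at most $D^{o(1)}$.

By \eqref{eq:cells}, the left-hand side of \eqref{eq:jensen} is now at most $D^{o(1)}\sum_i|B_i|^2\leq D^{o(1)}/Q$.
This is a contradiction.
\end{proof}

\section{Reducing root recurrence to positivity of entropy}\label{sec:entropy}

We turn to Theorem~\ref{thm:recurrence}.
Let $k\in\{1,2\}$, $G=\SL_n(\R)^k$ and $\mu=\mu^{(k)}$.
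All random variables below are internal.
We write $f\lesssim g$ if $\EE(f-g)_+$ is bounded by a constant depending only on $n$, and $f\approx g$ if also $g\lesssim f$.
Note that $f\lesssim g$ and $\EE(g-f)\leq O(1)$ together imply $f\approx g$.

For a finite-valued random variable $\xi$, let $I(\xi\mid\zeta)$ be minus the logarithm of the conditional probability, given $\zeta$, of the value taken by $\xi$.
Its expectation is the conditional entropy $H(\xi\mid\zeta)$.
Besides the chain rule, we use two facts.
\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} We have $I(\xi\mid\zeta,\zeta')\lesssim I(\xi\mid\zeta)$.
\item\label{I2} If on an event $\mathcal G$ the variable $\xi$ takes at most $M$ values for each value of $\zeta$, then $1_{\mathcal G}I(\xi\mid\zeta)\lesssim\log M$.
\end{enumerate}
Both hold because the difference $f$ of the two sides satisfies $\EE2^f\leq2$.

\subsection{Boxes}
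A \emph{weight} is a $k$-tuple $m=(m_i)$ of $n\times n$ matrices such that all diagonal entries equal one positive infinite number, and $(m_i)_{pr}\leq(m_i)_{pq}+(m_i)_{qr}$ for all $i,p,q,r$.
Weights are compared entrywise.
Define
\begin{align*}
B_C(m)=\{h\in G:\ |(h_i-1)_{pq}|\leq C\,2^{-(m_i)_{pq}}\text{ for all }i,p,q\},\qquad B(m)=B_1(m).
\end{align*}
For $z\in X^k$, define a measure on $G$ by $\mu_z(S)=\int\#\{h\in S:hz=z'\}\de\mu(z')$, and put
\begin{align*}
\Ical_m(z)=-\log\mu_z(B(m)).
\end{align*}
Let $\partial t$ have entries $t_p-t_q$ in every factor.
As $\mu$ is $A$-invariant,
\begin{align}\label{eq:equivariance}
\Ical_m=\Ical_{m-\partial t}\circ a_t.
\end{align}

Given a weight $m^0$, we \emph{sample in $B(m^0)$} as follows.
Choose $z$ according to $\mu$, choose $h$ independently and uniformly in $B(m^0)$, and set $o=h^{-1}z$.
By unfolding, the law of $(o,h)$ on $X^k\times B(m^0)$ is
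\begin{align}\label{eq:sampling}
\vol(B(m^0))^{-1}\de\mu_o(h)\de o.
\end{align}
Thus, given $o$, the law of $h$ is the normalized restriction of $\mu_o$ to $B(m^0)$.

Let $m\geq m^0$ be a weight.
A finite partition $\xi$ of $B(m^0)$ has \emph{shape} $m$ if the cell $\xi(h)$ of any $h$ lies in $B_{O(1)}(m)h$, and every right translate of $B(m)$ meets $O(1)$ cells.
We identify $\xi$ with the random variable $\xi(h)$.
The following is proved in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:dictionary}
Partitions of shape $m$ exist, and they have $\ll\vol B(m^0)/\vol B(m)$ cells.
The join of partitions of shapes $m$ and $m'$ has shape $\max(m,m')$.
If $\xi$ has shape $m$ and $C>0$ depends only on $n$, then
\begin{align*}
-\log\mu_o(\xi(h))\approx-\log\mu_z(B_C(m))\approx\Ical_m(z)\lesssim-\log\vol B(m).
\end{align*}
In particular, $I(\xi\mid o)\approx\Ical_m(z)-\Ical_{m^0}(z)\lesssim\log\big(\vol B(m^0)/\vol B(m)\big)$.
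\end{lemma}

Let $\one_\alpha$ be the tuple of matrices with entry $1$ at $\alpha$ in every factor and zeros elsewhere.
Let $\one'_\alpha$ have this entry in the first factor only.
For a fixed integer $L\geq1$, and whenever both subscripts are weights, set
\begin{align*}
\Delta_\alpha(m,L)=\Ical_{m+L\one_\alpha}-\Ical_m,\qquad\Delta'_\alpha(m,L)=\Ical_{m+L\one'_\alpha}-\Ical_m.
\end{align*}
These functions are non-negative and $\lesssim2L$.
If $m\leq\tilde m$ have the same entries at $\alpha$ in every factor, then
\begin{align}\label{eq:monotone}
\Delta_\alpha(\tilde m,L)\lesssim\Delta_\alpha(m,L).
\end{align}
To see this, sample in $B(m)$ and apply \ref{I1} to partitions of shapes $m+L\one_\alpha$ and $\tilde m$.
The same holds for $\Delta'_\alpha$, where the entries at $\alpha$ need only agree in the first factor.

\subsection{Choice of the scale}
Enlarge $T_0=o(\log D)$ to an infinite power of two such that the factors $D^{o(1)}$ in Lemmas~\ref{lem:cusp} and \ref{lem:slab}(ii) are at most $2^{T_0}$.
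Let $\tau_\alpha(N)$ be the weight with entry $0$ at $\alpha$ and all other entries $N$, in every factor.
Its box is a tube of width $2^{-N}$ around a unit piece of $u_\alpha(\R)^k$.

By \eqref{eq:monotone}, the function $N\mapsto\EE\Delta_\alpha(\tau_\alpha(N),L)$ on $N\geq T_0$ is within $O(1)$ of its running infimum.
The latter is non-increasing and lies in $[0,2L+O(1)]$.
Given a power of two $M$, sum these infima over both values of $k$, all roots, both $\Delta$ and $\Delta'$, and all $L\leq M$.
The sum is $O(M^2)$.
So it drops by at most $1$ on one of the first $O(M^2)$ intervals $[M^{2l}T_0,M^{2l+2}T_0]$.
Let $T$ be the geometric midpoint of that interval, and let $M$ tend to infinity slowly with $j$.
We obtain a power of two $T$ with $T_0=o(T)$ and $T=o(\log D)$ such that
\begin{align}\label{eq:stable}
\EE\Delta_\alpha(\tau_\alpha(T/C),L)-\EE\Delta_\alpha(\tau_\alpha(CT),L)=O(1)
\end{align}
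for all fixed $C\geq1$ and $L$.
The implicit constant depends only on $n$, and the same bound holds for $\Delta'$.
We set
\begin{align*}
J_\alpha(L)=\Delta_\alpha(\tau_\alpha(T),L),\qquad J'_\alpha(L)=\Delta'_\alpha(\tau_\alpha(T),L).
\end{align*}

\begin{lemma}\label{lem:sandwich}
Let $m$ be a weight and $t\in\Acal$.
Suppose that, in every factor, $m-\partial t$ has entry $0$ at $\alpha$ and all its other entries are positive and $\asymp T$.
Then $\Delta_\alpha(m,L)\approx J_\alpha(L)\circ a_t$ and $\Delta'_\alpha(m,L)\approx J'_\alpha(L)\circ a_t$.
\end{lemma}

\begin{proof}
By \eqref{eq:equivariance} we may assume $t=0$.
Then $m$ and $\tau_\alpha(T)$ both lie between $\tau_\alpha(T/C)$ and $\tau_\alpha(CT)$ for some fixed $C$.
Now use \eqref{eq:monotone} and \eqref{eq:stable}.
\end{proof}

Let $\Acal_\alpha=\{t\in\Acal:\alpha(t)=0\}$.
Taking $m=\tau_\alpha(T)$, we see that
\begin{align}\label{eq:kerinv}
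J_\alpha(L)\circ a_t\approx J_\alpha(L),\qquad J'_\alpha(L)\circ a_t\approx J'_\alpha(L)\qquad(t\in\Acal_\alpha).
\end{align}

\subsection{Entropy of a root}

\begin{lemma}\label{lem:limit}
As $L\to\infty$ through fixed powers of two, $f_L=\st\min\{J_\alpha(L)/L,3\}$ converges in $L^1(\Omega_k)$ to an $\Acal_\alpha$-invariant function $\ent_\alpha$.
In the same way, $J'_\alpha$ defines an $\Acal_\alpha$-invariant function $\ent'_\alpha\leq\ent_\alpha$.
\end{lemma}

The truncation changes $J_\alpha(L)/L$ by $O(1/L)$ in $L^1$, and we will not mention it again.
For $k=1$ we have $\ent'_\alpha=\ent_\alpha$.

\begin{proof}
We treat $J'$; the argument for $J$ is the same.
Fix $t\in\R^n$ with $\alpha(t)=1$.
By \eqref{eq:monotone} and Lemma~\ref{lem:sandwich},
\begin{align*}
\Delta'_\alpha(\tau_\alpha(T)+lL\one'_\alpha,L)\gtrsim\Delta'_\alpha(\tau_\alpha(T)+lL\one_\alpha,L)\approx J'_\alpha(L)\circ a_{lLt}.
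\end{align*}
The left-hand sides for $0\leq l<M$ add up to $J'_\alpha(ML)$.
So the average $f_{L,M}$ of the functions $f_L\circ a_{lLt}$ over these $l$ satisfies $\|(f_{L,M}-f_{ML})_+\|_1\ll1/L$.
In particular $\int f_{ML}\geq\int f_L-O(1/L)$, and so $\int f_L$ converges.
It follows that $\|f_{L,M}-f_{ML}\|_1\to0$ as $L\to\infty$, uniformly over powers of two $M$.
For each $L$, the averages $f_{L,M}$ converge as $M\to\infty$ by the mean ergodic theorem.
Hence $(f_L)$ is a Cauchy sequence.
Invariance of the limit follows from \eqref{eq:kerinv}.
\end{proof}

\begin{proposition}\label{prop:entropy to recurrence}
The root $\alpha$ is recurrent on $\{\ent_\alpha>0\}$.
\end{proposition}

\begin{proof}
It suffices to consider an internal set $E$ of positive measure on which $\ent_\alpha\geq\epsilon$ for a fixed $\epsilon>0$.
Sample in $B(\tau_\alpha(T))$.
Let $\tilde h$ be a conditionally independent copy of $h$ given $o$, and put $\tilde z=\tilde ho$.
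By Jensen's inequality, $z$ and $\tilde z$ both lie in $E$ with probability at least $\mu(E)^2$.

We always have $\tilde hh^{-1}\in B_C(\tau_\alpha(T))$ for some $C=C(n)\geq1$.
Given $(o,h)$, the probability that $\tilde hh^{-1}\in B_C(\tau_\alpha(T)+L\one_\alpha)$ is at most
\begin{align*}
\mu_z\big(B_C(\tau_\alpha(T)+L\one_\alpha)\big)\big/\mu_o\big(B(\tau_\alpha(T))\big).
\end{align*}
By Lemma~\ref{lem:dictionary}, minus the logarithm of this ratio is $\approx J_\alpha(L)(z)$.
On $E$, the latter tends to infinity in probability as $L\to\infty$.
So for a large fixed $L$, there is an outcome with $z,\tilde z\in E$ in which $\tilde hh^{-1}$ has an entry at $\alpha$ of size greater than $2^{-L}$.
\end{proof}

\subsection{Entropy across a cut}
Let $\Pi$ denote conditional expectation with respect to the $\Acal$-invariant sets.
On $\Omega_2$, let $\bar\ent_\alpha(x,y)$ be the value at $y$ of the function $\ent_\alpha$ on $\Omega_1$.

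\begin{lemma}\label{lem:cut}
For every cut, the following hold almost everywhere:
\begin{align*}
\sum_{\alpha\in I\times I^c}\Pi\ent_\alpha\geq\tfrac12\ \text{ on }\Omega_1,\qquad
\sum_{\alpha\in I\times I^c}\Pi\ent_\alpha\geq\sum_{\alpha\in I\times I^c}\Pi\bar\ent_\alpha\ \text{ on }\Omega_2.
\end{align*}
Moreover, $\ent_\alpha\leq\ent'_\alpha+\bar\ent_\alpha$ on $\Omega_2$ for every root $\alpha$.
\end{lemma}

\begin{proof}
Let $m(s)$ be the weight with entries $T+s$ on $I\times I^c$ and $T$ elsewhere.
For a fixed integer $R\geq1$, set
\begin{align*}
\Psi_R=(\Ical_{m(RT)}-\Ical_{m(0)})/(RT).
\end{align*}
By Lemma~\ref{lem:dictionary}, this function is bounded up to an error of infinitesimal $L^1$-norm.

Pass from $m(0)$ to $m(RT)$ through the weights $m(s)$ with $L\mid s$, raising one root of the cut by $L$ at a time.
When $\alpha=(p,q)$ is raised from $T+s$, Lemma~\ref{lem:sandwich} applies with $t=s\one_I+\frac T2(\one_{\{p\}}-\one_{\{q\}})$.
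So the increment is $\approx J_\alpha(L)\circ a_t$.
Each root is raised $RT/L$ times.
Integrating over an arbitrary $\Acal$-invariant set and letting $L\to\infty$, we obtain
\begin{align}\label{eq:cutsum}
\Pi(\st\Psi_R)=\sum_{\alpha\in I\times I^c}\Pi\ent_\alpha.
\end{align}

By Lemma~\ref{lem:cusp}, almost every $z$ has $\lambda_1\geq2^{-T_0}$ in each factor.
For such $z$, the map $h\mapsto hz$ is injective on $B(m(0))$ by \eqref{eq:endlower}.
Hence $\Ical_m(z)=-\log\mu(B(m)z)$ for all $m\geq m(0)$.
Together with Lemma~\ref{lem:dictionary}, this gives $0\leq\Ical_{m(0)}\ll T$ almost everywhere.

Let $k=1$.
For $t=\frac{RT}2\one_I$, the weight $m=m(RT)-\partial t$ has entries $T+\frac{RT}2$ on both $I\times I^c$ and $I^c\times I$.
So any $h\in B(m)$ commutes with the diagonal matrix $\one_I$ up to $o(\delta)$, where $\delta=2^{-RT/2}\geq D^{-\kappa}$.
Let $v\in x$ and $w\in x^\vee$ be shortest vectors.
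The vectors $v'=hv\in hx$ and $w'=(h^{-1})^{\mathrm t}w\in(hx)^\vee$ satisfy
\begin{align*}
\langle\one_I,v'w'\rangle=\langle h^{-1}\one_Ihv,w\rangle=\langle\one_I,vw\rangle+o(\delta).
\end{align*}
Lemma~\ref{lem:slab}(ii) therefore gives $\mu(B(m)x)\ll2^{T_0}\delta$.
By \eqref{eq:equivariance}, $\Psi_R\geq\frac12-O(1/R)$ almost everywhere.
Letting $R\to\infty$ in \eqref{eq:cutsum} proves the first inequality.

Let $k=2$.
Projecting to the second factor, $\Ical_{m(RT)}(x,y)\geq\Ical_{m(RT)}(y)$ almost everywhere.
So $\Psi_R(x,y)\geq\Psi_R(y)-O(1/R)$.
The proof of \eqref{eq:cutsum} applies equally to the functions pulled back from $\Omega_1$, and the second inequality follows.

Finally, sample in $B(\tau_\alpha(T))$ and let $\xi_i$ be the dyadic interval of length $2^{-L}$ containing $(h_i)_\alpha$.
By the chain rule and \ref{I1},
\begin{align*}
I(\xi_1,\xi_2\mid o)\lesssim I(\xi_1\mid o)+I(\xi_2\mid o_2).
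\end{align*}
The pair $(o_2,h_2)$ is a sample for $\mu^{(1)}$.
So Lemma~\ref{lem:dictionary} turns this into $J_\alpha(L)(z)\lesssim J'_\alpha(L)(z)+J_\alpha(L)(y)$, which gives the last assertion.
\end{proof}

\section{Proving positivity of entropy}\label{sec:commutator}

Lemma~\ref{lem:cut} gives positivity on average, for some root in each cut.
We now use commutators to pass to all roots and almost all points.

\subsection{The commutator relation}

\begin{proposition}\label{prop:commutator}
Let $p,q,r$ be distinct.
Almost everywhere on $\Omega_k$, if $\ent'_{pq}>0$ and $\ent'_{qr}>0$, then $\ent'_{pr}>0$.
\end{proposition}

\begin{proof}
Take $(p,q,r)=(1,2,3)$.
If the proposition fails, there are a fixed $\epsilon>0$ and an internal set $E$ of positive measure on which $\ent'_{12},\ent'_{23}\geq\epsilon$ and $\ent'_{13}=0$.
Let $L$ be a large fixed power of two.

Write $[m_{12},m_{23},m_{13}]$ for the tuple with these three entries in every factor and all other entries $10T$.
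If the three entries lie in $[0,2T]$ and $m_{13}\leq m_{12}+m_{23}$, it is a weight.
We sample in $B([0,0,0])$.
Let $\ha,\hb,\hc\in\R^k$ be the entries of $h$ at $12$, $23$ and $13$; products of these vectors are taken coordinatewise.
For two points $h,\tilde h$ of the box, the corresponding entries of $\tilde hh^{-1}$ are, up to $O(2^{-10T})$,
\begin{align}\label{eq:heisenberg}
\tilde\ha-\ha,\qquad\tilde\hb-\hb,\qquad\tilde\hc-\hc-(\tilde\ha-\ha)\hb.
\end{align}
The third expression also equals $(\tilde\hc-\tilde\ha\tilde\hb)-(\hc-\ha\hb)+\tilde\ha(\tilde\hb-\hb)$.

Let $\xi$ be the dyadic cube of side $2^{-2T}$ containing $\ha$.
For $0\leq\ell\leq2T$, let $\zeta_\ell$ be the dyadic cube of side $2^{-\ell}$ containing $(\hb,\hc-\ha\hb)$.
By \eqref{eq:heisenberg}, these partitions have shapes $[2T,0,0]$ and $[0,\ell,\ell]$.
Let $\tilde h$ be a conditionally independent copy of $h$ given $(o,\zeta_{2T})$.
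We mark the objects attached to it by a tilde; in particular $\tilde z=\tilde ho$.

\medskip
\textsc{Step 1:} \textit{Choice of a level.}

By Lemma~\ref{lem:dictionary}, the difference $H(\xi\mid o)-H(\xi\mid o,\zeta_{2T})$ equals
\begin{align*}
\EE\big(\Ical_{[2T,0,0]}-\Ical_{[0,0,0]}\big)-\EE\big(\Ical_{[2T,2T,2T]}-\Ical_{[0,2T,2T]}\big)+O(1).
\end{align*}
For any fixed power of two $L'$, split both terms into $2T/L'$ increments of length $L'$.
Lemma~\ref{lem:sandwich} applies to the root $12$ at $[s,0,0]$ and at $[s,2T,2T]$, with $t=(s,0,3T,0,\ldots)$.
So every increment has expectation $\EE J_{12}(L')+O(1)$, and the difference is $O(T/L')$.
As $L'$ is arbitrary, the mutual information of $\xi$ and $\zeta_{2T}$ given $o$ is $o(T)$.

By conditional independence, the mutual information of $(\xi,\tilde\xi)$ and $\zeta_{2T}$ given $o$ is at most twice as large.
Apply the chain rule along $\zeta_0,\zeta_L,\ldots,\zeta_T$.
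We find $\ell<T$ such that the mutual information of $(\xi,\tilde\xi)$ and $\zeta_{\ell+L}$ given $(o,\zeta_\ell)$ is at most $1$.
Put $a=a_t$ for $t=(0,0,-\ell,0,\ldots)\in\Acal_{12}$.

Let $\beta$ be the dyadic interval of length $2^{-\ell-L/2}$ containing the first coordinate $\hb_1$, and set $\mathcal F=(o,\zeta_\ell,\xi,\tilde\xi)$.
Since $\zeta_{\ell+L}$ determines $\beta$, the choice of $\ell$ and \ref{I1} give
\begin{align}\label{eq:beta}
I(\beta\mid\mathcal F)\approx I(\beta\mid o,\zeta_\ell)\approx\Delta'_{23}([0,\ell,\ell],\tfrac L2)(z)\approx J'_{23}(\tfrac L2)(az).
\end{align}
In the last step we used Lemma~\ref{lem:sandwich} with $t=(-T,0,-\ell,0,\ldots)$, and \eqref{eq:kerinv}.

Similarly, let $\gamma$ be the dyadic interval of length $2^{-\ell-L}$ containing $\hc_1$.
By \eqref{eq:heisenberg}, the join of $\xi$, $\zeta_\ell$ and $\gamma$ has shape $[2T,\ell,\ell]+L\one'_{13}$.
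Using $t=(0,-T,-\ell,0,\ldots)$, we get
\begin{align}\label{eq:gamma}
I(\gamma\mid o,\zeta_\ell,\xi)\approx\Delta'_{13}([2T,\ell,\ell],L)(z)\approx J'_{13}(L)(az).
\end{align}
The same holds with tildes, as $(o,\tilde h)$ and $(o,h)$ have the same law.

\medskip
\textsc{Step 2:} \textit{Recovering $\hb$ from $\hc$.}

Since $h$ and $\tilde h$ lie in the same cell of $\zeta_{2T}$, we have
\begin{align*}
\tilde\hc-\hc=(\tilde\ha-\ha)\hb+O(2^{-2T}).
\end{align*}
So on the event $\mathcal G=\{|\tilde\ha_1-\ha_1|>2^{-L/2}\}$, the variables $\mathcal F,\gamma,\tilde\gamma$ leave only $O(1)$ possibilities for $\beta$.
By the chain rule,
\begin{align*}
I(\beta\mid\mathcal F)\leq I(\gamma\mid\mathcal F)+I(\tilde\gamma\mid\mathcal F,\gamma)+I(\beta\mid\mathcal F,\gamma,\tilde\gamma).
\end{align*}
Combining \ref{I1}, \ref{I2}, \eqref{eq:beta} and \eqref{eq:gamma} yields
\begin{align}\label{eq:key}
1_{\mathcal G}\,J'_{23}(\tfrac L2)(az)\lesssim J'_{13}(L)(az)+J'_{13}(L)(a\tilde z).
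\end{align}

\medskip
\textsc{Step 3:} \textit{Conclusion.}

Given $(o,h)$, the probability that $\mathcal G$ fails is at most
\begin{align*}
\mu_z\big(B_C([0,2T,2T]+\tfrac L2\one'_{12})\big)\big/\mu_o(\zeta_{2T}(h))
\end{align*}
for some $C=C(n)$.
By Lemmas~\ref{lem:dictionary} and \ref{lem:sandwich}, minus the logarithm of this ratio is $\approx J'_{12}(\frac L2)(z)$, and by \eqref{eq:kerinv} it is also $\approx J'_{12}(\frac L2)(az)$.
As $\ent'_{12}\geq\epsilon$ on $E$, the probability that $az\in E$ and $\mathcal G$ fails tends to zero as $L\to\infty$.
By Jensen's inequality, $az$ and $a\tilde z$ both lie in $E$ with probability at least $\mu(E)^2$.

Integrate \eqref{eq:key} over the event $\{az\in E,\ a\tilde z\in E\}$, divide by $L$, take standard parts, and let $L\to\infty$.
The lower limit of the left-hand side is at least $\frac\epsilon2\PP(E)^2$.
The right-hand side tends to zero because $\ent'_{13}=0$ on $E$.
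This is a contradiction.
\end{proof}

\subsection{From positive measure to full measure}
Let $f_\alpha$ be the indicator of $\{\ent'_\alpha>0\}$, and put $d_\alpha=\Pi f_\alpha$.

\begin{proposition}\label{prop:full}
Let $E\subset\Omega_k$ be the $\Acal$-invariant set on which every cut contains a root with $d_\alpha>0$.
Then $\ent'_\alpha>0$ almost everywhere on $E$, for every root $\alpha$.
\end{proposition}

\begin{proof}
Let $\alpha,\alpha'$ be roots which are neither equal nor opposite.
Then $\Acal_\alpha+\Acal_{\alpha'}=\Acal$.
As $\Acal$ is abelian, the conditional expectations onto the invariant functions of these two subgroups commute, and their product is $\Pi$.
So if $f$ and $f'$ are bounded and invariant under $\Acal_\alpha$ and $\Acal_{\alpha'}$, respectively, then
\begin{align}\label{eq:independent}
\Pi(ff')=\Pi f\cdot\Pi f'.
\end{align}

For distinct $p,q,r$, Proposition~\ref{prop:commutator} gives
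\begin{align}\label{eq:transitive}
f_{pq}f_{qr}\leq f_{pr}f_{qr},\qquad f_{pq}f_{qr}\leq f_{pq}f_{pr}.
\end{align}
By \eqref{eq:independent}, $d_{pr}\geq\max(d_{pq},d_{qr})$ wherever $d_{pq}$ and $d_{qr}$ are both positive.
From now on we work on $E$.
There the directed graph $\{\alpha:d_\alpha>0\}$ is strongly connected, so it is complete.
By symmetry, $d_{pr}=d_{pq}=d_{qr}$ for all distinct $p,q,r$.
As $n\geq3$, all $d_\alpha$ equal one function $d>0$.
Both sides of each inequality in \eqref{eq:transitive} now have conditional expectation $d^2$.
Hence they are equal, and in particular
\begin{align}\label{eq:equal}
f_{12}f_{23}=f_{13}f_{23}=f_{12}f_{13}.
\end{align}

For $t\in\Acal$, put $\psi_t=\Pi\big(f_{12}\cdot(f_{12}\circ a_t)\big)$ and $\chi_t=\Pi\big(f_{23}\cdot(f_{23}\circ a_t)\big)$.
If $t\in\Acal_{13}$, multiply \eqref{eq:equal} by its translate under $a_t$ and apply \eqref{eq:independent}.
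This gives $\psi_t\chi_t=d\chi_t=d\psi_t$, so $\psi_t\in\{0,d\}$ almost everywhere.
The same holds for every $t\in\Acal=\Acal_{13}+\Acal_{12}$, since $f_{12}$ is $\Acal_{12}$-invariant.

Let $t\in\Acal$, fix an integer $M\geq1$, and set $s=t/M!$.
Where $d>1/M$, the sets $\{f_{12}\circ a_{ls}=1\}$ for $0\leq l\leq M$ cannot be pairwise disjoint on any $\Acal$-invariant set of positive measure.
So almost everywhere on $\{d>1/M\}$ we have $\psi_{ls}=d$ for some $1\leq l\leq M$.
On the invariant set $\{\psi_{ls}=d\}$, the function $f_{12}$ is invariant under $a_{ls}$, hence under its power $a_t$.
Letting $M\to\infty$, we see that $f_{12}$ is $\Acal$-invariant on $E$.
Thus $f_{12}=d>0$, that is, $f_{12}=1$.
The other roots follow by relabeling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recurrence}]
On $\Omega_1$ we have $\ent'_\alpha=\ent_\alpha$, and by Lemma~\ref{lem:cut} the set $E$ in Proposition~\ref{prop:full} is conull.
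So all $\ent_\alpha$ are positive almost everywhere.
Part (a) follows from Proposition~\ref{prop:entropy to recurrence}.

On $\Omega_2$, let $E$ be as in Proposition~\ref{prop:full}.
There $\ent_\alpha\geq\ent'_\alpha>0$ for every root.
The complement of $E$ is covered by the $\Acal$-invariant sets
\begin{align*}
E_I^0=\{d_\alpha=0\text{ for all }\alpha\in I\times I^c\}.
\end{align*}
On $E_I^0$, each $\alpha\in I\times I^c$ has $\ent'_\alpha=0$, so $\ent_\alpha\leq\bar\ent_\alpha$ by Lemma~\ref{lem:cut}.
The inequality for the sum over the cut in that lemma forces $\ent_\alpha=\bar\ent_\alpha$ almost everywhere on $E_I^0$.
We have just seen that $\bar\ent_\alpha$ is positive.
By Proposition~\ref{prop:entropy to recurrence}, part (b) holds with $E_I=E\cup E_I^0$.
\end{proof}

This completes the proof of Theorems~\ref{thm:main} and \ref{thm:main2}.

\appendix

\section{Boxes and partitions}\label{sec:appendix}

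\begin{proof}[Proof of Lemma~\ref{lem:dictionary}]
For fixed $C$ there is a fixed $C'$ with
\begin{align*}
B_C(m)B_C(m)\subset B_{C'}(m),\qquad B_C(m)^{-1}\subset B_{C'}(m).
\end{align*}
The first inclusion follows from the triangle inequalities.
For the second, expand $h^{-1}$ in powers of $h-1$.
The entries of the $l$-th power are sums over paths of length $l$.
Any $n$ consecutive steps of a path contain a cycle, whose weight is at least the infinite diagonal entry of $m$.
So the series converges, with the required bounds.

In each factor, use all entries but the last diagonal one as coordinates.
Haar measure has density $\asymp1$ on $B_C(m)$ in these coordinates.
So $\vol B_C(m)$ is comparable, in terms of $C$, to the product of the corresponding numbers $2^{-(m_i)_{pq}}$.
Consequently, $B_C(m)$ is covered by $O_{C,C''}(1)$ right translates of $B_{C''}(m)$, for any fixed $C''>0$.

Take a maximal family of disjoint translates $B(m)g_l$ with $g_l\in B(m^0)$.
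It has $\ll\vol B(m^0)/\vol B(m)$ members.
Assign each $h\in B(m^0)$ to the first $l$ for which $B(m)h$ meets $B(m)g_l$.
By comparing volumes, this is a partition of shape $m$.
Each of its cells meets $O(1)$ cells of any other partition of shape $m$, which bounds the number of cells.
The assertion on joins follows from $B_C(m)\cap B_C(m')=B_C(\max(m,m'))$.

Let $\xi$ have shape $m$, and note that $\mu_z(B_C(m))=\mu_o(B_C(m)h)$.
The sets $B_C(m)P$ for $P\in\xi$ have bounded overlap and lie in $B_{O(1)}(m^0)$.
Since $\int\mu_o(S)\de o=\vol(S)$, the formula \eqref{eq:sampling} gives
\begin{align*}
\EE\,\frac{\mu_z(B_C(m))}{\mu_o(\xi(h))}\leq\frac1{\vol B(m^0)}\int\sum_{P\in\xi}\mu_o(B_C(m)P)\de o\ll1.
\end{align*}
Hence $-\log\mu_o(\xi(h))\lesssim-\log\mu_z(B_C(m))$.

Conversely, split each cell into $O(1)$ pieces to obtain a partition $\xi'$ with $\xi'(h)\subset B_C(m)h$ for all $h$.
By \ref{I2},
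\begin{align*}
-\log\mu_z(B_C(m))\leq-\log\mu_o(\xi'(h))\lesssim-\log\mu_o(\xi(h)).
\end{align*}
This proves the two relations $\approx$, the second by taking $C=1$.

The trivial partition has shape $m^0$, so $\Ical_{m^0}(z)\approx-\log\mu_o(B(m^0))$.
Together with \ref{I2}, this gives the assertions on $I(\xi\mid o)$.
Finally, \eqref{eq:sampling} shows that $\EE[1/\mu_o(B(m^0))]\leq\vol(X^k)/\vol B(m^0)$.
Hence $\Ical_{m^0}\lesssim-\log\vol B(m^0)$ for every weight $m^0$.
\end{proof}

\end{document}
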